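\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{pf}{\noindent{\bf Proof.}}{\hfill\rule{1ex}{1ex}\medskip}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}

\title{Caffarelli's Alternative in\\ Obstacle Problems with Concave\\ and Other Nonconvex Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
In the obstacle problem for a convex fully nonlinear operator, the free boundary is regular wherever the contact set has positive density. We show that this is false for concave operators in every dimension $n\ge4$. We construct a Bellman operator and a homogeneous solution whose contact set has any prescribed density in $(0,1)$ and whose free boundary is not a manifold. No homogeneous example exists for a concave operator in lower dimensions. In the plane we prove Caffarelli's alternative for every uniformly elliptic operator, allowing VMO dependence on the point.
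\end{abstract}

\section{Introduction}

\noindent
This paper concerns nonnegative functions $u\in W^{2,n}_{loc}(B_1)$ which satisfy
\begin{equation}\label{eq:OP}
 F(D^2u,x)=\chi_{\{u>0\}}\quad\text{a.e. in } B_1\subset\R^n .
\end{equation}
The operator is measurable in $x$, and each $F(\cdot,x)$ belongs to the class $\cE$ of functions $G$ on symmetric matrices such that
\begin{equation}\label{eq:ell}
 G(0)=0,\qquad \lambda\tr N\le G(M+N)-G(M)\le\Lambda\tr N\quad\text{for } N\ge0 .
\end{equation}
Here $0<\lambda\le\Lambda$. A right hand side $f\chi_{\{u>0\}}$, with $f$ between two positive constants, is reduced to \eqref{eq:OP} by dividing by $f$.

For the Laplacian, Caffarelli \cite{C1,C2} proved that at each free boundary point either the contact set $\{u=0\}$ has density zero, or it has density $1/2$ and the free boundary is a $C^1$ hypersurface nearby. Lee \cite{L} extended the regularity theorem to convex operators, such as $\max_{a\in\cA}\tr(aD^2u)$. Convexity is also assumed in the later free boundary results of \cite{FS,IM,SY}. It makes the pure second derivatives of $u$ supersolutions, and this forces blowup limits to be convex.

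Whether convexity can be dropped has been an open question. The first case is that of concave operators, such as $\min_{a\in\cA}\tr(aD^2u)$. After a change of sign, this is the usual Bellman equation with the obstacle on the other side, as in a game between a controller and a stopper. The Evans--Krylov theorem still applies and solutions are still $C^{1,1}$. Cao and Li \cite{CL} study global solutions for convex operators, and for concave ones when $n=2$. Lee and Park \cite{LP} treat a special class of nonconvex operators, and Zahl \cite{Z} studies the related Alt--Phillips problem without convexity.

Our main theorem answers the question in the negative.

\begin{theorem}[Failure of the Alternative]\label{main}
Let $n\ge4$ and $0<\vartheta<1$. There are a compact set $\cA$ of positive definite matrices and a nonnegative $u\in C^{1,1}(\R^n)$ such that
\begin{enumerate}
\item $\min_{a\in\cA}\tr(aD^2u)=\chi_{\{u>0\}}$ a.e. in $\R^n$,
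\item $u$ is homogeneous of degree two and is not convex,
\item $\{u=0\}$ has density $\vartheta$ at the origin, and
\item the free boundary is $\Gamma\times\R^{n-4}$, where $\Gamma\subset\R^4$ is the cone over an embedded analytic torus in $S^3$.
\end{enumerate}
In particular the free boundary is not a topological manifold near the origin.
\end{theorem}

In the plane, on the other hand, no structure is needed. (The terms VMO and Reifenberg vanishing are defined in Sections 2 and 4.)

\begin{theorem}[The Alternative in the Plane]\label{plane}
Suppose that
\begin{enumerate}
\item $n=2$ and $u\ge0$ satisfies \eqref{eq:OP},
\item $F(\cdot,x)$ satisfies \eqref{eq:ell}, and
\item $F$ is VMO in $x$.
\end{enumerate}
Then at each free boundary point in $B_{1/2}$ the density of $\{u=0\}$ exists and equals $0$ or $1/2$. The points of density $1/2$ form a relatively open set $S$, and the free boundary is Reifenberg vanishing on compact subsets of $S$. If $F$ does not depend on $x$, then $S$ is locally a $C^1$ curve.
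\end{theorem}

Our starting point is the method of Blank and Hao \cite{BH} for linear operators with VMO coefficients, which builds on \cite{B,BT}. They compare the solution at each scale with a solution of a frozen problem, use nondegeneracy to show that the contact sets are close in measure, and iterate. No monotonicity formula is involved. The method therefore carries over to \eqref{eq:OP}, where it reduces the alternative to the convexity of global solutions. We prove this convexity in the plane, and for homogeneous solutions of concave equations in $\R^3$. Thus four is the first dimension in which Theorem \ref{main} can hold. The alternative for solutions in $\R^3$ with no homogeneity remains open.

To prove Theorem \ref{main} we choose the function first and build the operator from its Hessians. This strategy is the one of Nadirashvili, Tkachev and Vl\u adu\c t \cite{NV,NTV}. Their singular solutions cannot solve concave equations, because of the Evans--Krylov theorem, so we need a different function. We start from
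\[
 \frac{(|\zeta|^2-|z|^2)_+^2}{|\zeta|^2},\qquad(\zeta,z)\in\mathbb{C}^2 .
\]
It solves a concave equation whose ellipticity degenerates along $\{z=0\}$. We remove the degeneracy by adding a small saddle in $z$ whose axes make half a turn as $\zeta$ makes a full turn. Sections 5 and 6 contain the construction and are independent of Sections 3 and 4.

\section{Preliminaries and Basic Estimates}

\noindent
Our notation is as follows:
\[
\begin{array}{ll}
\Omega(u),\ \Lambda(u) & \text{the sets } \{u>0\} \text{ and } \{u=0\}\\
FB(u) & \text{the free boundary } \partial\Omega(u)\cap\Lambda(u)\\
d_u(y,r) & |\Lambda(u)\cap B_r(y)|/|B_r|\\
u_{y,r}(x) & r^{-2}u(y+rx)\\
a\cdot M & \tr(aM)\\
\mathcal{M}^{\pm} & \text{the Pucci operators with constants } \lambda,\Lambda\\
\mathcal{S} & \text{viscosity solutions of } \mathcal{M}^-(D^2w)\le0\le\mathcal{M}^+(D^2w).
\end{array}
\]
We say that $F$ is \emph{VMO in $x$} if
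\begin{equation}\label{eq:vmo}
 \inf_{G\in\cE}\ \frac1{|B_r|}\int_{B_r(y)}\sup_M\frac{|F(M,x)-G(M)|}{1+|M|}\,dx\longrightarrow0
\end{equation}
as $r\to0$, uniformly over balls $B_r(y)\subset B_1$.

\begin{definition}[Global Solutions]
A \emph{global solution} for $G\in\cE$ is a continuous $v\ge0$ on $\R^n$ with $\Lambda(v)\neq\emptyset$ such that, in the viscosity sense, $G(D^2v)\le1$ in $\R^n$ and $G(D^2v)=1$ in $\Omega(v)$.
\end{definition}

We recall some standard estimates, for which see \cite{CC,CCKS}. They hold for global solutions and for solutions of \eqref{eq:OP}, provided $B_{2r}(y)$ lies in the domain. The Krylov--Safonov theory gives interior H\"older estimates and
\begin{equation}\label{eq:growth}
 \sup_{B_r(y)}u\le C\,(u(y)+r^2).
\end{equation}
The maximum principle for $u-|x-y|^2/(2n\Lambda)$ in $\Omega(u)$ gives nondegeneracy:
\begin{equation}\label{eq:nondeg}
 \sup_{B_r(y)}u\ge\frac{r^2}{2n\Lambda}\qquad\text{for } y\in\overline{\Omega(u)} .
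\end{equation}
Suppose that the operator does not depend on $x$. Then the interior $C^{1,\alpha}$ estimate and \eqref{eq:growth} show that $u\in C^1$ and $|\nabla u|\le C\dist(\cdot,\Lambda(u))$. Every derivative $\partial_eu$ belongs to $\mathcal{S}$ in $\Omega(u)$. If $n=2$ (Nirenberg), or if $G$ is concave (Evans and Krylov), then solutions of $G(D^2u)=1$ in $B_1$ satisfy
\begin{equation}\label{eq:C2a}
 \|u\|_{C^{2,\alpha}(B_{1/2})}\le C(1+\|u\|_{L^\infty(B_1)}).
\end{equation}
(See \cite[Chapter 4]{FR}.) In these two cases \eqref{eq:growth} and \eqref{eq:C2a} give a universal $C^{1,1}$ bound near the free boundary, and on all of $\R^n$ for global solutions.

\begin{lemma}[Compactness]\label{compact}
Let $v_k$ be either global solutions for operators in $\cE$ with $0\in FB(v_k)$, or rescalings $u_{y_k,r_k}$ of a solution of \eqref{eq:OP}, where $F$ is VMO in $x$, $y_k\in FB(u)\cap B_{1/2}$ and $r_k\to0$. Then a subsequence converges locally uniformly to a global solution $v$ with $0\in FB(v)$. Along it,
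\begin{itemize}
\item[A.] each compact subset of $\Omega(v)$ eventually lies in $\Omega(v_k)$, and
\item[B.] each compact subset of the interior of $\Lambda(v)$ eventually lies in $\Lambda(v_k)$.
\end{itemize}
\end{lemma}

\begin{pf}
The functions converge along a subsequence by \eqref{eq:growth} and the H\"older estimate. The class $\cE$ is compact under locally uniform convergence. In the second case, \eqref{eq:vmo} shows that along a subsequence the rescaled operators converge to some $G\in\cE$ in $L^n_{loc}$ with respect to $x$, uniformly for bounded $M$. So the limit is a global solution, by the stability of viscosity solutions \cite[Theorem 3.8]{CCKS}. Item A is immediate. Item B and the fact that $0\in FB(v)$ follow from \eqref{eq:nondeg}.
\end{pf}

\section{Global Solutions in Low Dimensions}

We first need a substitute for the inequality which convex operators give for $v_{ee}$. It comes from the classical observation that derivatives of solutions of planar equations satisfy equations in divergence form \cite[Chapter 12]{GT}. The passage from homogeneous functions in $\R^3$ to the plane is as in \cite{HNY}.

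\begin{lemma}[No Negative Minimum]\label{nomin}
Let $v$ be a global solution for $G$. Suppose that either
\begin{itemize}
\item[(i)] $n=2$, or
\item[(ii)] $n=3$, $G$ is concave and $v$ is homogeneous of degree two.
\end{itemize}
Then for no unit vector $e$ does $v_{ee}$ attain a negative minimum over $\Omega(v)$.
\end{lemma}

\begin{pf}
Suppose that the minimum $-m<0$ is attained at $x_0\in\Omega(v)$, and take $e=e_1$. We claim that $v_{11}=-m$ near $x_0$.

In case (i) let $h^\delta(x)=(v(x+\delta e_1)-v(x))/\delta$. Near $x_0$ this $C^2$ function solves a linear equation $a\cdot D^2h^\delta=0$ with measurable $\lambda I\le a\le\Lambda I$.

In case (ii) the point $x_0$ is not on the $x_1$ axis, because $v_{11}=2v/|x|^2>0$ at the points of $\Omega(v)$ on that axis. So we may assume that its third coordinate is $1$. Let $Lx=x+\delta x_3e_1$ and $h^\delta(x)=(v(Lx)-v(x))/(\delta x_3)$. This $C^2$ function is homogeneous of degree one, and $h^\delta\to v_1$ in $C^1$ near $x_0$. Differentiating $\delta x_3h^\delta=v\circ L-v$ twice gives
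\[
 x_3D^2h^\delta(x)=\delta^{-1}\big(D^2v(Lx)-D^2v(x)\big)+o(1)
\]
uniformly near $x_0$. Hence $a\cdot D^2h^\delta=o(1)$ for some measurable $\lambda I\le a\le\Lambda I$. Since $D^2h^\delta(x)x=0$, the restriction of $h^\delta$ to $\{x_3=1\}$ satisfies a planar equation of the same kind.

In both cases we have a planar equation $a\cdot D^2h^\delta=f^\delta$, with ellipticity independent of $\delta$ and $f^\delta\to0$ uniformly. The function $p=\partial_1h^\delta+m$ is an average of values of $v_{11}+m$, so it is nonnegative. It is a weak solution of
\[
 \partial_1\Big(\frac{a_{11}\partial_1p+2a_{12}\partial_2p}{a_{22}}\Big)+\partial_2\partial_2p=\partial_1\Big(\frac{f^\delta}{a_{22}}\Big).
\]
Harnack's inequality \cite[Theorems 8.17 and 8.18]{GT} gives $\sup p\le C\inf p+o(1)$ on a fixed disc about $x_0$. Letting $\delta\to0$ proves the claim.

It follows that $v_{11}=-m$ on a component of $\Omega(v)$. Then $s\mapsto v(x_0+se_1)$ is a concave parabola until it vanishes, and it vanishes with nonzero slope. This is impossible for a nonnegative $C^1$ function.
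\end{pf}

The next proof follows Caffarelli's rescaling argument.

\begin{theorem}[Convexity]\label{convex}
In both cases of Lemma \ref{nomin}, $v$ is convex.
\end{theorem}

\begin{pf}
As $v\in C^{1,1}$, it is enough to exclude $\inf_{\Omega(v)}v_{ee}=-m<0$. Let $x_k$ be a minimizing sequence and $r_k=\dist(x_k,\Lambda(v))$. By \eqref{eq:growth} and \eqref{eq:C2a}, a subsequence of $v_k=v_{x_k,r_k}$ converges to a global solution $\bar v$, in $C^1_{loc}(\R^n)$ and in $C^2_{loc}(B_1\cup\Omega(\bar v))$. Thus $\bar v_{ee}(0)=-m$, which forces $\bar v(0)>0$, and $\bar v_{ee}\ge-m$ in $\Omega(\bar v)$. In case (i) this contradicts Lemma \ref{nomin}.

In case (ii) we may take $|x_k|=1$ and $x_k\to x_0$. By Lemma \ref{nomin} we have $x_0\notin\Omega(v)$, so $r_k\to0$. Euler's identity $(x_k+r_kx)\cdot\nabla v_k=2r_kv_k$ gives $x_0\cdot\nabla\bar v=0$. So $\bar v$ is a global solution in two variables. It is convex by case (i), which contradicts $\bar v_{ee}(0)<0$.
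\end{pf}

\begin{lemma}[No Corners]\label{corner}
Let $v$ be a convex global solution such that $0\in FB(v)$ and $\Lambda(v)$ has interior points. Then the tangent cone $K$ of $\Lambda(v)$ at $0$ is a half-space.
\end{lemma}

\begin{pf}
By Lemma \ref{compact}, a blowup limit of $v$ at $0$ is a convex global solution with contact set $K$. So assume $\Lambda(v)=K$. Choose $-e$ in the interior of $K$. By convexity $w=\partial_ev$ is positive in $\Omega(v)$, and we also have $w\le C|x|$.

Let $\Pi=\{x\cdot\nu>0\}\subset\Omega(v)$, with $|\nu|=1$. If $K$ is not a half-space, there is a unit vector $p\in\partial\Pi\cap\Omega(v)$. Put
\[
 \gamma(r)=\inf_{\Pi\cap B_r}\frac{w(x)}{x\cdot\nu}.
\]
Then $\gamma(r)\le C$, and $\gamma(1)>0$ by Hopf's barrier argument. Harnack's inequality in the cone $\Omega(v)$ gives $w\ge c\gamma(r)r$ in $B_{cr}(rp/2)$, with $c$ independent of $r$. The function $w-\gamma(r)\,x\cdot\nu$ is nonnegative and belongs to $\mathcal{S}$ in $\Pi\cap B_r$. For a small fixed $\delta$ it is at least $c\gamma(r)r/2$ at $r(p/2+\delta\nu)$. Harnack's inequality and Hopf's barrier then give $\gamma(r/2)\ge(1+c')\gamma(r)$, with $c'>0$ independent of $r$. This contradicts the bound on $\gamma$.
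\end{pf}

\begin{corollary}[Cones in Three Dimensions]\label{three}
If $n=3$ and $G$ is concave, then a nonzero global solution which is homogeneous of degree two is either a quadratic polynomial or of the form $c(x\cdot\nu)_+^2$.
\end{corollary}

\begin{pf}
The solution $v$ is convex. If $|\Lambda(v)|=0$, then $v\in C^{1,1}$ solves $G(D^2v)=1$ in all of $\R^3$, and \eqref{eq:C2a} on large balls shows that $D^2v$ is constant. Otherwise $\Lambda(v)$ is a half-space by Lemma \ref{corner}. A convex function which vanishes on a half-space depends on one variable only, and the equation then determines it.
\end{pf}

\section{Regularity of the Free Boundary in the Plane}

In this section $n=2$ and $u$ is as in Theorem \ref{plane}. We follow the scheme of \cite{BH,BT}, with the results of the last section in place of Caffarelli's theorem.

\begin{lemma}[Measure Stability]\label{meas}
In Lemma \ref{compact} we have $\chi_{\Lambda(v_k)}\to\chi_{\Lambda(v)}$ in $L^1_{loc}$.
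\end{lemma}

\begin{pf}
Items A and B give pointwise convergence off $\partial\Lambda(v)$. This set is null, because $\Lambda(v)$ is convex by Theorem \ref{convex}.
\end{pf}

\begin{theorem}[Propagation of Thickness]\label{strong}
Given $\epsilon\in(0,1/4)$, there are $r_0,\tau\in(0,1)$ with the following property. If $y\in FB(u)\cap B_{1/2}$, $r\le r_0$ and $d_u(y,r)\ge\epsilon$, then
\begin{equation}\label{eq:half}
 |d_u(y,s)-1/2|<\epsilon\qquad\text{for all } s\le\tau r .
\end{equation}
\end{theorem}

\begin{pf}
Let $v$ be a global solution with $0\in FB(v)$. By convexity $d_v(0,s)$ is at most $1/2$ and is nonincreasing in $s$. We claim that there is a $\tau=\tau(\epsilon)$ such that $d_v(0,1)\ge\epsilon$ implies $d_v(0,\tau)>1/2-\epsilon$. If not, Lemmas \ref{compact} and \ref{meas} produce a global solution with $d_v(0,1)\ge\epsilon$ and $d_v(0,s)\le1/2-\epsilon$ for every $s>0$. This contradicts Lemma \ref{corner}.

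Next, if $r_0$ is small, then \eqref{eq:half} holds for $s\in[\tau^2r,\tau r]$. Indeed, the same two lemmas would turn a sequence of counterexamples with $r\to0$ into a global solution violating the claim. In particular $d_u(y,\tau r)>1/2-\epsilon>\epsilon$. So we can repeat the argument at the radii $\tau r,\tau^2r,\dots$
\end{pf}

\begin{definition}[Reifenberg Vanishing]
The free boundary is \emph{Reifenberg vanishing} on $K\subset FB(u)$ if for $y\in K$ and small $r$ there are lines $\ell_{y,r}$ through $y$ such that the Hausdorff distance between $FB(u)\cap B_r(y)$ and $\ell_{y,r}\cap B_r(y)$ is $o(r)$, uniformly in $y\in K$.
\end{definition}

\noindent{\bf Proof of Theorem \ref{plane}.}
If $\limsup_{r\to0}d_u(y,r)>0$, then Theorem \ref{strong} applies for all small $\epsilon$, and $d_u(y,r)\to1/2$. For fixed $r$ the condition $d_u(y,r)>\epsilon$ is open in $y$. Hence $S$ is relatively open, and $d_u(y,r)\to1/2$ uniformly on each compact $K\subset S$.

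Now let $y_k\in K$ and $r_k\to0$. Any limit $v$ of $u_{y_k,r_k}$ is convex and has $d_v(0,s)=1/2$ for all $s$. So $v=c(x\cdot\nu)_+^2$, with $c$ bounded above and below by ellipticity. Items A and B of Lemma \ref{compact} show that the rescaled free boundaries converge to $\{x\cdot\nu=0\}$. This proves that the free boundary is Reifenberg vanishing on $K$.

Finally suppose that $F$ is independent of $x$, so that the convergence is in $C^1_{loc}$. We use an iteration as in \cite{DS}. Fix $y_0\in S$ and $\beta\in(0,1)$. Let $w$ be a positive multiple of a derivative $\partial_eu$. For $y\in S$ near $y_0$ and small $r$, consider the statement
\[
 (P_r)\qquad w\ge-1\ \text{ in } B_r(y),\qquad w\ge T\ \text{ in } B_r(y)\cap\{\dist(\cdot,\Lambda(u))\ge\delta r\}.
\]
Given $\delta$, we may assume that at all these points and scales $\Lambda(u)\cap B_{2r}(y)$ lies between two parallel half-planes a distance $\delta r/100$ apart. If $(P_r)$ holds, then $w^-$ is a subsolution in $B_r(y)$ supported in a strip of width $2\delta r$. So $w\ge-C\delta$ in $B_{r/4}(y)$ by the local maximum principle \cite[Theorem 4.8]{CC}. A Harnack chain of universal length gives $w\ge c(T+1)-1$ at the points of $B_{r/4}(y)$ whose distance to $\Lambda(u)$ is at least $\delta r/4$. Choose $T=2/c$, and $\delta$ small with $C\delta\le c/2$. Then $2w/c$ satisfies $(P_{r/4})$.

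For small $r$, the function $u_{y_0,r}$ is $C^1$ close to a half-plane solution with some normal $\nu$. So if $|e|=1$ and $e\cdot\nu\ge\beta$, a multiple of $\partial_eu$ satisfies $(P_r)$ at every $y\in FB(u)\cap B_r(y_0)$. Given $x\in\Omega(u)\cap B_{r/2}(y_0)$, we iterate at the free boundary point nearest to $x$ and get $\partial_eu(x)>0$. Thus near $y_0$ the free boundary is a Lipschitz graph, with a constant which tends to zero with $\beta$. Since $y_0\in S$ and $\beta$ are arbitrary, $S$ is $C^1$.
\hfill\rule{1ex}{1ex}

\section{Supports for Two Model Functions}

A function solves a concave elliptic equation if its set of Hessians has, at each of its points, a supporting hyperplane with a positive definite normal. In this section we find such hyperplanes for two explicit functions.

We write points of $\R^4=\mathbb{C}^2$ with $\zeta\ne0$ as
\[
 x=(\zeta,z)=(\rho e^{i\phi},\rho te^{i\theta}),\qquad\text{and we set}\qquad\sigma=2\theta-\phi .
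\]
All functions below are homogeneous of degree two. We regard their Hessians as maps on the cylinder $\cX=\{\rho=1\}$, and we use primes for the coordinates of a second point $x'\in\cX$. A symmetric matrix is split into $2\times2$ blocks: $A$ for the $\zeta$ variables, $C$ for the $z$ variables, and the mixed block $B$, whose rows correspond to $z$. Where $t>0$ we use the frame
\[
 e_1=(e^{i\phi},0),\quad e_2=(ie^{i\phi},0),\quad e_3=(0,e^{i\theta}),\quad e_4=(0,ie^{i\theta}).
\]
In this section and the next, $c_0$ and $C_0$ denote positive constants which may change from line to line.

The two functions are
\[
 v_0=\frac{|z|^4}{|\zeta|^2}=\rho^2t^4,\qquad
 v_*=v_0+\frac{\re(z^2\bar\zeta)}{|\zeta|}=\rho^2(t^4+t^2\cos\sigma).
\]
They are smooth for $\zeta\ne0$. Call their Hessians $H_0$ and $H_*$. In the frame, the blocks of $H_0$ are
\begin{equation}\label{eq:H0}
 A=t^4\diag(6,-2),\qquad B=t^3\diag(-8,0),\qquad C=t^2\diag(12,4).
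\end{equation}
With $c=\cos\sigma$ and $s=\sin\sigma$, the blocks of $D^2(\rho^2t^k\cos\sigma)$ are
\begin{equation}\label{eq:Hk}
\begin{gathered}
 A=(1-k)t^k\begin{pmatrix}(2-k)c&s\\ s&c\end{pmatrix},\qquad
 B=t^{k-1}\begin{pmatrix}k(2-k)c&ks\\ 2(k-2)s&2c\end{pmatrix},\\
 C=t^{k-2}\begin{pmatrix}k(k-1)c&-2(k-1)s\\ -2(k-1)s&(k-4)c\end{pmatrix}.
\end{gathered}
\end{equation}

\begin{definition}[Firm Supports]
Let $H$ be $H_0$ or $H_*$, and let $Z\subset\cX$ be finite. A symmetric matrix $a$ \emph{firmly supports $H$ on $Z$} if $a\cdot H$ attains its minimum exactly on $Z$, these minima are nondegenerate, and $a\cdot H\ge c_0t^4-C_0$ on $\cX$.
\end{definition}

\begin{lemma}[Persistence]\label{persist}
Let $a_0$ firmly support $H$ on $Z$. Then there are $\epsilon_0,c_0>0$ and disjoint small coordinate balls $N_p$ about the points $p\in Z$ with the following property. Suppose that
\[
 |a-a_0|\le\epsilon_0,\qquad|\hat H-H|\le\epsilon_0(1+t^4),\qquad\|\hat H-H\|_{C^2(\cup N_p)}\le\epsilon_0,
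\]
and that $f=a\cdot\hat H$ has a critical point $x$ with $|x-p|\le\epsilon_0$. Then $f(x')\ge f(x)+c_0|x'-x|^2$ on $N_p$, and $f>f(x)$ outside the union of the balls.
\end{lemma}

\begin{pf}
Choose the balls so that $a_0\cdot H$ is uniformly convex on each of them in local coordinates. Outside them, $a_0\cdot H$ exceeds its minimum by a positive multiple of $1+t^4$. Both properties survive the perturbation, since $|H|\le C_0(1+t^4)$.
\end{pf}

For $t>0$, let $a(x)$ be the matrix which in the frame at $x$ is
\begin{equation}\label{eq:a}
 a(x)=\begin{pmatrix}19&0&7t&0\\ 0&27&0&\frac{27}4t\\ 7t&0&3t^2&0\\ 0&\frac{27}4t&0&3t^2\end{pmatrix}.
\end{equation}
It is positive definite, since $57>49$ and $81>(27/4)^2$. Both $a$ and $H_0$ are even in $x$. Let $\bar x=(1,1)\in\mathbb{C}^2$ and $\bar a=a(\bar x)$.

\begin{lemma}[The Untwisted Function]\label{base}
Let $x\in\cX$ with $t>0$. Then $a(x)$ firmly supports $H_0$ on $\{x,-x\}$, and $dH_0(x)$ is injective. For every smooth function $V$,
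\begin{equation}\label{eq:euler}
 a(x)\cdot D^2\big(\rho^2V(t)\cos\sigma\big)(x)=8\big[(t\partial_t-2)(t\partial_t-5)V\big]\cos\sigma .
\end{equation}
\end{lemma}

\begin{pf}
Let $\Psi(t,\phi,\theta)=\bar a\cdot H_0$. From \eqref{eq:H0},
\begin{align*}
 \Psi&=t^4(60+64\sin^2\phi)-t^3(112\cos\theta\cos\phi+108\sin\theta\sin\phi)+48t^2\\
 &=-4+4(t-1)^2(15t^2+2t+1)+64t^4\sin^2\phi\\
 &\qquad+110t^3\big(1-\cos(\theta-\phi)\big)+2t^3\big(1-\cos(\theta+\phi)\big).
\end{align*}
So $\bar a$ firmly supports $H_0$ on $\{\bar x,-\bar x\}$. The general case follows from
\begin{equation}\label{eq:scale}
 a(x)\cdot H_0(x')=t^4\,\Psi(t'/t,\phi'-\phi,\theta'-\theta).
\end{equation}
Differentiating $a(x)\cdot dH_0(x)=0$ shows that the bilinear form $-da\cdot dH_0$ is the Hessian of $a(x)\cdot H_0$ at $x$. It is nondegenerate, so $dH_0$ is injective.

It is enough to check \eqref{eq:euler} for $V=t^k$. By \eqref{eq:Hk} this is the identity
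\[
 19(k-1)(k-2)+27(1-k)+14k(2-k)+27+3(k^2-4)=8(k-2)(k-5).
\]
\end{pf}

The matrices $a(x)$ degenerate as $t\to0$. For $v_*$ this can be avoided.

\begin{lemma}[The Twisted Function]\label{twist}
For each $T>0$ there is a compact set $\cA_T$ of positive definite matrices such that
\begin{itemize}
\item[A.] $a\cdot H_*\ge c_0t^4-C_0$ on $\cX$ for all $a\in\cA_T$, and
\item[B.] each $x\in\cX$ with $t\le T$ minimizes $a\cdot H_*$ over $\cX$ for some $a\in\cA_T$.
\end{itemize}
\end{lemma}

\begin{pf}
By \eqref{eq:H0} and \eqref{eq:Hk}, the blocks of $H_*$ satisfy
\[
 \tr A=4t^4-t^2c,\qquad\tr C=16t^2,\qquad B=\begin{pmatrix}-8t^3&2ts\\ 0&2tc\end{pmatrix}.
\]
On $2\times2$ matrices define $\|B\|^2=\tr(B^TB)+\det B$. This quadratic form is positive definite and is invariant under rotations on either side. Let $\langle\cdot,\cdot\rangle$ be its inner product. For $H_*$ we have $\|B\|^2=64t^6+4t^2-16t^4c$, which says that
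\begin{equation}\label{eq:cone}
 \|B\|^2=\Big(\tr A+\frac14\Big)\tr C .
\end{equation}

We now return to the standard basis. For a $2\times2$ matrix $P$, let $a_P$ be the symmetric matrix such that
\[
 a_P\cdot M=\tr A_M-2\langle P,B_M\rangle+\|P\|^2\tr C_M ,
\]
where $A_M,B_M,C_M$ are the blocks of $M$. After rotating the two factors of $\mathbb{C}^2$ we have $P=\diag(p_1,p_2)$. Then $a_P$ has blocks $I$, $\|P\|^2I$ and $-\diag(p_1+p_2/2,\,p_2+p_1/2)$. Now $\|P\|^2-(p_1+p_2/2)^2=3p_2^2/4$, and likewise with the indices exchanged. Hence
\begin{equation}\label{eq:aP}
 a_P\ge0,\qquad\text{and}\qquad a_P>0\ \text{ if }\det P\ne0 .
\end{equation}
For $t>0$ let $P(x)=B/\tr C$, computed from $H_*(x)$, so that $\det P(x)=-c/16$. Completing the square in \eqref{eq:cone} gives
\begin{equation}\label{eq:square}
 a_P\cdot H_*(x')=-\frac14+16t'^2\,\|P-P(x')\|^2\qquad\text{if } t'>0 .
\end{equation}
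If $t'=0$ the left side is $0$, and for large $t'$ it is $4t'^4+O(t'^3)$.

By compactness it suffices to construct the matrices for $x$ near a given point $x_0$, with uniform bounds. There are three cases.

\smallskip
\emph{Case 1: $t>0$ and $c\ne0$ at $x_0$.} By \eqref{eq:aP} and \eqref{eq:square} we can take $a_{P(x)}$.

\smallskip
In the other cases we will show that $dH_*(x_0)$ is injective and that some $a_0>0$ firmly supports $H_*$ on $\{x_0\}$. This is enough. For $x$ near $x_0$, we project $a_0$ onto the orthogonal complement of the range of $dH_*(x)$ and apply Lemma \ref{persist}.

\smallskip
\emph{Case 2: $t>0$ and $c=0$ at $x_0$.} On the surface $\{t>0,\ c=0\}$ we have $s=\pm1$ and $e^{i\phi}=-ise^{2i\theta}$. Viewing complex numbers as vectors in $\R^2$, we find there that
\[
 P(x)=\tfrac18\,e^{i\theta}\otimes\big(e^{2i\theta}(t^{-1}+4ist)\big).
\]
The range of this matrix determines $e^{2i\theta}$. The second factor then determines $t$, $s$ and the sign of $e^{i\theta}$, because $t^{-1}>0$. Varying $\theta$ turns the range, while varying $t$ fixes the range and changes the second factor to first order. So $P$ is an injective immersion on this surface. Since $\det P=-c/16$, it follows that $P(x')=P(x_0)$ only for $x'=x_0$, and that $dP(x_0)$ is injective. Therefore $dH_*(x_0)$ is injective, and by \eqref{eq:square} the matrix $a_{P(x_0)}$ firmly supports $H_*$ on $\{x_0\}$.

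This matrix is only semidefinite, so we must improve it. Suppose that $M=dH_*(x_0)e\ge0$ for a tangent vector $e$. By \eqref{eq:aP}, the function $P\mapsto a_P\cdot M$ is nonnegative. It vanishes at $P(x_0)$, because $x_0$ is a critical point of $a_{P(x_0)}\cdot H_*$. So its gradient vanishes there, which means that $B_M=P(x_0)\tr C_M$. This is the equation $dP(x_0)e=0$, and hence $e=0$. Thus the range of $dH_*(x_0)$ contains no nonzero semidefinite matrix. By separation, it is orthogonal to some $a_1>0$. We take $a_0=a_{P(x_0)}+\epsilon a_1$ with $\epsilon$ small.

\smallskip
\emph{Case 3: $t=0$ at $x_0$.} The function $v_*$ is invariant under the rotations $(\zeta,z)\mapsto(e^{2i\gamma}\zeta,e^{i\gamma}z)$, so we may take $x_0=(1,0)$. In the standard basis $C_{11}-C_{22}=8\re z^2+4\cos\phi$. For $a_0=\diag(1,1,\frac12,\frac32)$ we get
\[
 a_0\cdot H_*=4t^4-t^2c+16t^2-4\re z^2-2\cos\phi\ \ge\ 4t^4+11t^2-2\cos\phi ,
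\]
with equality at $x_0$. So $a_0$ is a firm support. We have $\tr(B^TB)\ge4|z|^2$, while on the circle $\{z=0\}$ we have $B=0$ and $\partial_\phi C\ne0$. So $dH_*(x_0)$ is injective.
\end{pf}

\section{Singular Free Boundaries in Four Dimensions}

Let $Q=|\zeta|^2-2|z|^2$. Then
\[
 u_0=Q+v_0=\rho^2(1-t^2)^2
\]
vanishes with its gradient on $\{t=1\}$. Adding $Q$ translates all Hessians by one matrix and does not affect supports. We will perturb $u_0$ by approximately $\eta w$, where
\[
 w=\rho^2(t^2-t^5)\cos\sigma .
\]
By \eqref{eq:euler} we have $a(x)\cdot D^2w(x)=0$. Some care is needed because $w$ is odd, so that the perturbed Hessians at $x$ and $-x$ are close but different. Near the free boundary we deal with this by solving an exact equation.

\begin{lemma}[Solutions Near the Free Boundary]\label{CK}
There is a concave function $G_0$ on symmetric matrices which is analytic near $H_0(\{1/2<t<2\})$ and satisfies
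\begin{equation}\label{eq:G0}
 G_0(H_0(x))=0,\qquad DG_0(H_0(x))=a(x)\qquad\text{for } 1/2<t<2 .
\end{equation}
There are also a $\delta\in(0,1/8)$ and, for small $|\eta|$, functions $\tilde v_\eta$ on $\{|t-1|<4\delta\}$, homogeneous of degree two and analytic in $(x,\eta)$, such that
\begin{enumerate}
\item $G_0(D^2\tilde v_\eta)=0$,
\item $Q+\tilde v_\eta$ vanishes with its gradient on $\Gamma_\eta=\{t=1+\frac38\eta\cos\sigma\}$, and
\item $\tilde v_\eta=v_0+\eta w+O(\eta^2)$.
\end{enumerate}
\end{lemma}

\begin{pf}
Let $Y$ be the quotient of $\cX\cap\{1/2\le t\le2\}$ by $x\mapsto-x$, and set
\[
 G_0(M)=\min_{y\in Y}\ a(y)\cdot\big(M-H_0(y)\big).
\]
This function is concave. Let $M=H_0(x)$ with $1/2<t<2$. By \eqref{eq:scale} the minimum is zero, is attained only at $y=x$, and is nondegenerate there. The analytic implicit function theorem gives the analyticity of $G_0$ and \eqref{eq:G0}.

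We look for $\tilde v_\eta=\rho^2W$, using the variables $\tau=t-\frac38\eta\cos\sigma$, $\phi$, $\theta$ and $\eta$. Item 2 prescribes the analytic data $W=2t^2-1$ and $W_\tau=4t$ on $\{\tau=1\}$. At $\eta=0$ these are the data of $v_0$. Since $a(x)>0$, the equation in item 1 can be solved analytically for $W_{\tau\tau}$ near the jet of $v_0$. The Cauchy--Kovalevskaya theorem gives a solution near each point of the torus $\{\tau=1,\ \eta=0\}$. By uniqueness these solutions fit together, and $\tilde v_0=v_0$.

The derivative $\dot v=\partial_\eta\tilde v_\eta|_{\eta=0}$, taken at fixed $x$, solves $a(x)\cdot D^2\dot v=0$. On $\cX\cap\{t=1\}$ we have $\partial_t^2u_0=8$, so differentiating item 2 gives $\dot v=0$ and $\partial_t\dot v=-3\cos\sigma$ there. These are the Cauchy data of $w$, and therefore $\dot v=w$.
\end{pf}

Let $\xi:\R\to[0,1]$ be smooth, with $\xi=0$ on $(-\infty,1]$ and $\xi=1$ on $[2,\infty)$. For a constant $t_0\in(0,1/4)$ to be chosen, let $g$ be a smooth function with bounded support on $[0,\infty)$ such that
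\[
 g(t)=1-\xi(t/t_0)\,t^3\qquad\text{for } 0\le t\le2 .
\]
Let $\kappa$ be smooth, equal to $1$ for $|t-1|\le2\delta$, and equal to $0$ for $|t-1|\ge3\delta$. For small $\eta>0$ define
\begin{equation}\label{eq:veta}
 v_\eta=v_0+\eta\,g(t)\,\rho^2t^2\cos\sigma+\kappa(t)\,(\tilde v_\eta-v_0-\eta w).
\end{equation}
This function is smooth for $\zeta\ne0$, and it equals $\tilde v_\eta$ for $|t-1|\le2\delta$. Its last term is $\eta^2\rho^2R_\eta(t,\phi,\theta)$, where $R_\eta$ is supported in $|t-1|\le3\delta$ and is bounded in every $C^k$ norm, uniformly in $\eta$. Put
\[
 u_\eta=Q+v_\eta,\qquad H_\eta=D^2v_\eta,\qquad\cX_\eta=\cX\cap\{t\le1+\tfrac38\eta\cos\sigma\}.
\]

\begin{theorem}[Uniformly Elliptic Supports]\label{supports}
We can choose $t_0$ so that the following holds for every small $\eta>0$. There are matrices $b_x$, for $x\in\cX_\eta$, which lie in a compact set of positive definite matrices (depending on $\eta$) and satisfy
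\begin{equation}\label{eq:supp}
 b_x\cdot D^2u_\eta(x')\ \ge\ b_x\cdot D^2u_\eta(x)\ \ge\ c_0>0\qquad\text{for all } x,x'\in\cX_\eta .
\end{equation}
\end{theorem}

\begin{pf}
We divide $\cX_\eta$ into three regions. The constants $t_0$ and $T$ are fixed in Step 1, and $\eta$ is chosen last. For the second inequality in \eqref{eq:supp} we will use
\begin{equation}\label{eq:pos}
 a(x)\cdot D^2u_0(x)=92-24t^2-4t^4\ge64\qquad\text{for } 0<t\le1 .
\end{equation}

\emph{Step 1: $T\sqrt\eta\le t\le1-\delta$.}
Let $x=(e^{i\phi_0},re^{i\theta_0})$ be in this region. Set $L(\zeta,z)=(e^{i\phi_0}\zeta,re^{i\theta_0}z)$, so that $L\bar x=x$ and $L\bar aL^T=a(x)$. With $\mu=\eta/r^2\le T^{-2}$ and $\sigma_0=2\theta_0-\phi_0$, we have
\begin{equation}\label{eq:resc}
 r^{-4}v_\eta\circ L=v_0+\mu\hat w+\mu^2\hat R,
\end{equation}
where
\[
 \hat w=g(rt)\rho^2t^2\cos(\sigma+\sigma_0),\qquad\hat R=\rho^2R_\eta(rt,\phi+\phi_0,\theta+\theta_0).
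\]
Uniformly in $r\le1$ and in the other parameters, $\hat w$ and $\hat R$ are bounded in $C^k$ near compact subsets of $\cX$, and
\begin{equation}\label{eq:tail}
 |D^2\hat w|+|D^2\hat R|\le C_0(1+t^2)\qquad\text{on }\cX .
\end{equation}
Let $\hat H$ be the Hessian of \eqref{eq:resc}. We seek $a$ near $\bar a$ such that $\bar x$ minimizes $a\cdot\hat H$ over $\cX$. Then $b_x=LaL^T$ satisfies the first inequality in \eqref{eq:supp}.

Take $\epsilon_0$ and the balls $N=N_{\bar x}$ and $-N=N_{-\bar x}$ from Lemma \ref{persist}, applied to $\bar a$ and $H_0$. Shrink $\epsilon_0$ so that $\bar a\ge2\epsilon_0I$ and $\epsilon_0\sup_{t\le1}|D^2u_0|\le1$.

At $\bar x$ we have $\bar x\cdot\nabla\hat w=2g(r)\cos\sigma_0$ and $\partial_\theta\hat w=-2g(r)\sin\sigma_0$. So $q=\nabla\hat w(\bar x)$ satisfies $|q|\ge g(r)>0$. Define a symmetric matrix $b$ by
\[
 b\cdot M=-|q|^{-2}\,q\cdot M\bar x .
\]
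By homogeneity, every matrix in the range of $dH_0(\bar x)$ annihilates $\bar x$, and $D^2\hat w(\bar x)\bar x=q$. Hence
\[
 b\cdot dH_0(\bar x)=0,\qquad b\cdot D^2\hat w(\bar x)=-1,\qquad|b|\le2/g(r).
\]
Let $E=\bar a\cdot D^2\hat w(\bar x)$. By \eqref{eq:euler}, $E=0$ unless $t_0\le r\le2t_0$. In that range $g(r)\ge1/2$ and $|E|\le C_1t_0^3$, with $C_1$ depending only on $\xi$. Fix $t_0$ so that $|Eb|\le\epsilon_0/3$. Since $g\ge\delta$ on $[0,1-\delta]$, we can then fix $\epsilon>0$ so that $\epsilon|b|\le\epsilon_0/3$. The matrix $\tilde a=\bar a+(E+\epsilon)b$ satisfies
\[
 |\tilde a-\bar a|\le2\epsilon_0/3,\qquad\tilde a\cdot dH_0(\bar x)=0,\qquad\tilde a\cdot D^2\hat w(\bar x)=-\epsilon .
\]
Let $a$ be the projection of $\tilde a$ onto the orthogonal complement of the range of $d\hat H(\bar x)$. As $dH_0(\bar x)$ is injective, $a=\tilde a+O(\mu)$. For small $\mu$, Lemma \ref{persist} applies to $f=a\cdot\hat H$ at $\bar x$. It gives $f\ge f(\bar x)$ outside $-N$. For $x'\in N$ we use that $H_0$ is even and $D^2\hat w$ is odd:
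\begin{align*}
 f(-x')&=f(x')-2\mu\,a\cdot D^2\hat w(x')+O(\mu^2)\\
 &\ge f(\bar x)+c_0|x'-\bar x|^2+2\mu\epsilon-C_0\mu|x'-\bar x|-C_0\mu^2\\
 &\ge f(\bar x)+2\mu\epsilon-C_0'\mu^2 .
\end{align*}
So $\bar x$ is a global minimum once $\mu$ is small. We fix $T$ large enough to ensure this.

Because $T\sqrt\eta\le r\le1$, the matrices $b_x=LaL^T$ are uniformly positive definite for fixed $\eta$. Also $|b_x-a(x)|\le\epsilon_0$, so \eqref{eq:pos} gives $b_x\cdot D^2u_\eta(x)\ge60$ for small $\eta$.

\smallskip
\emph{Step 2: $t\le T\sqrt\eta$.}
Use \eqref{eq:resc} with $r=\sqrt\eta$ and $\phi_0=\theta_0=0$, so that $\mu=1$. Now $\hat H=H_*$ for $t\le t_0/\sqrt\eta$, and $|\hat H-H_*|\le C_0(1+t^2)$ everywhere by \eqref{eq:tail}. The point $y=L^{-1}x$ has $t\le T$. Let $a\in\cA_T$ be the matrix which Lemma \ref{twist} gives for $y$. If $\eta$ is small, then $a\cdot\hat H(x')\ge a\cdot\hat H(y)$ for $t'\le t_0/\sqrt\eta$ by item B. For larger $t'$ the same inequality follows from item A, since
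\[
 a\cdot\hat H(x')\ge c_0t'^4-C_0(1+t'^2)
\]
while $a\cdot\hat H(y)$ is bounded independently of $\eta$. Again we set $b_x=LaL^T$. Uniformly in this region,
\[
 b_x\cdot D^2u_\eta(x)=2(a_{11}+a_{22})+o(1)\qquad\text{as }\eta\to0 ,
\]
and this is bounded below by a positive constant.

\smallskip
\emph{Step 3: $t\ge1-\delta$.}
Let $b_x=DG_0(H_\eta(x))$. As $\eta\to0$, this tends to $a(x)$ uniformly. So $b_x$ is uniformly positive definite, and $b_x\cdot D^2u_\eta(x)\ge60$ by \eqref{eq:pos}. If $x'\in\cX_\eta$ has $t'\ge1-2\delta$, then concavity gives
\[
 b_x\cdot\big(H_\eta(x')-H_\eta(x)\big)\ge G_0(H_\eta(x'))-G_0(H_\eta(x))=0 .
\]
If $t'\le1-2\delta$, then $a(x)\cdot(H_0(x')-H_0(x))$ has a positive lower bound by Lemma \ref{base} and compactness. So the left side above is positive for small $\eta$.
\end{pf}

We can now prove the main theorem.

\medskip
\noindent{\bf Proof of Theorem \ref{main}.}
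Let $n=4$ and fix a small $\eta$. Set $u=u_\eta$ in the cone
\[
 \Omega=\{\zeta\ne0,\ t<1+\tfrac38\eta\cos\sigma\},
\]
and $u=0$ elsewhere. By item 2 of Lemma \ref{CK} and homogeneity, $u\in C^{1,1}(\R^4)$. On $\cX_\eta$ the function $u_\eta$ is $C^2$ close to $(1-t^2)^2$. So it is positive away from $t=1$, and strictly convex in $t$ near $t=1$. Hence $u>0$ in $\Omega$. The free boundary is $\Gamma_\eta\cup\{0\}$, which is the cone over an embedded analytic torus.

Let $\cA$ be the closure of
\[
 \Big\{\frac{b_x}{b_x\cdot D^2u_\eta(x)}\ :\ x\in\cX_\eta\Big\}.
\]
By Theorem \ref{supports} this is a compact set of positive definite matrices. If $x'\in\Omega\cap\cX$, then \eqref{eq:supp} gives $a\cdot D^2u(x')\ge1$ for all $a\in\cA$, with equality for the matrix indexed by $x'$. So $\min_{\cA}a\cdot D^2u=1$ in $\Omega$. Outside $\overline\Omega$ the minimum is zero. The function $u$ is not convex, since it vanishes at $(1,\pm2)$ and is positive at $(1,0)$.

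For $\gamma>0$, the function $u(\zeta,\gamma z)$ solves a problem of the same form, with $\cA$ replaced by a congruent set. The density of its contact set at the origin is continuous in $\gamma$. It tends to $0$ as $\gamma\to0$ and to $1$ as $\gamma\to\infty$, so it takes the value $\vartheta$.

For $n>4$, extend $u$ to be independent of the remaining variables, and replace each $a\in\cA$ by $\diag(a,I)$. The local homology of the free boundary at the origin is the reduced homology of a torus, shifted in degree. So the free boundary is not a manifold there.
\hfill\rule{1ex}{1ex}

\begin{remark}[The Operator]
The operator in Theorem \ref{main} is concave, uniformly elliptic, positively homogeneous and independent of $x$. We do not claim that it is invariant under all rotations, and we have not estimated its ellipticity ratio.
\end{remark}

\end{document}
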